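\documentclass{amsart}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem*{defnintro}{Definition}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\Pc}{\operatorname{Pc}}
\newcommand{\ess}{\operatorname{ess}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Nor}{\operatorname{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
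\newcommand{\h}{\mathfrak{h}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\title[Artin groups on non-complete graphs]{Isomorphisms and automorphisms of Artin groups on non-complete graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the isomorphism problem for every Artin group whose defining graph has no generalised leaves: another graph defines the same group if and only if the two graphs are twist equivalent. This covers all Artin groups with cyclic abelianisation on non-complete graphs, and every labelling of almost every graph, with no restriction on the dimension. We also prove that every irreducible Artin group on a non-complete graph has acylindrically hyperbolic automorphism group, and that every non-Abelian Artin group has property $R_\infty$.
\end{abstract}

\maketitle

\section*{Introduction}
A \emph{labelled graph} is a finite simplicial graph $\Gamma$ in which each edge $\{a,b\}$ carries an integer $m_{ab}\ge2$. We write $S$ for the vertex set, and put $m_{ab}=\infty$ for distinct non-adjacent vertices. The \emph{Artin group} $A_\Gamma$ is generated by $S$, with a relation $aba\cdots=bab\cdots$ for each edge, both sides having length $m_{ab}$. Adding the relations $a^2=1$ gives the \emph{Coxeter group} $W_\Gamma$. The \emph{irreducible components} of a set $U\subseteq S$ are the connected components of the graph on $U$ in which $a$ and $b$ are joined when $m_{ab}\ne2$, and $\Gamma$ is \emph{irreducible} if $S$ has only one.

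Jones, Mangioni, and Sartori \cite{JMS} used cyclic splittings to study isomorphisms of Artin groups with arbitrary labels. They showed that the isomorphism types of the parabolic subgroups on the blocks of $\Gamma$ are invariants of $A_\Gamma$, and that $\Aut(A_\Gamma)$ is acylindrically hyperbolic when $A_\Gamma$ is torsion-free and $\Gamma$ has a non-central separating vertex. Neither result gives information when $\Gamma$ has no separating vertex. Here we work with the splittings that exist as soon as $\Gamma$ misses one edge.

\subsection*{The isomorphism problem.}
Let $S=X\sqcup K\sqcup K^\perp\sqcup Y$, where $K$ is irreducible and generates a finite subgroup of $W_\Gamma$ with longest element $w_K$, the set $K^\perp$ consists of the other vertices commuting with $K$, and no edge joins $X$ to $Y$. The associated \emph{twist} replaces each edge $\{y,k\}$, for $y\in Y$ and $k\in K$, by an edge $\{y,w_Kkw_K\}$ with the same label. Two labelled graphs are \emph{twist equivalent} if they are related by twists and isomorphisms. This relation is decidable, and twist equivalent graphs define isomorphic Artin groups \cite{BMMN}.

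The main question on isomorphisms of Artin groups is when the converse holds (see \cite{JMStwist}). It does within the right-angled \cite{Droms}, spherical \cite{Paris}, and large-type classes \cite{Crisp,Vaskou}; see \cite{BGP,HNRSV,JMStwist,Sartori} for further partial results. We prove it under a local condition which restricts neither the size of the labels nor the dimension.

An \emph{odd component} of $\Gamma$ is the vertex set $O$ of a connected component of the graph obtained by deleting the edges with even labels. Its \emph{star} $\st(O)$ consists of $O$ and all its neighbours in $\Gamma$. A vertex $a$ is \emph{dominated} if $\lk(a)\subseteq\st(b)$ for some vertex $b\ne a$.

\begin{defnintro}
Let $O$ be an odd component, and let $K$ be the irreducible component of $\st(O)$ containing it. We call $O$ a \emph{generalised leaf} if either $K$ is a single dominated vertex (the \emph{toral} case), or $K$ is a clique with at least two vertices (the \emph{braided} case).
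\end{defnintro}

The simplest examples are the tips of the toral and braided even leaves of \cite{JMS}. A \emph{transvection} of $A_\Gamma$ is an automorphism which multiplies all vertices of an odd component $O$ by an element of $\langle S-O\rangle$ commuting with $\st(O)$, and fixes the other vertices.

\begin{thmintro}[see Section~\ref{sec:iso}]\label{thmA}
Let $\Gamma$ be a labelled graph without generalised leaves, and let $\Gamma'$ be any labelled graph. Then $A_\Gamma\cong A_{\Gamma'}$ if and only if $\Gamma$ and $\Gamma'$ are twist equivalent. Moreover, after precomposing with transvections, any isomorphism $A_\Gamma\to A_{\Gamma'}$ sends each vertex to a conjugate of a vertex or of its inverse.
\end{thmintro}

\begin{corintro}\label{corB}
Suppose that one of the following holds:
\begin{enumerate}
\item $\Gamma$ is not complete and $A_\Gamma$ has cyclic abelianisation;
\item no vertex of $\Gamma$ is dominated.
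\end{enumerate}
Then $A_\Gamma$ determines $\Gamma$ up to twist equivalence among all labelled graphs, so one can decide whether a given Artin group is isomorphic to $A_\Gamma$. Furthermore, the pure Artin group $\ker(A_\Gamma\to W_\Gamma)$ is characteristic.
\end{corintro}

Condition (2) does not involve the labels, and the proportion of graphs on $n$ numbered vertices which fail it is at most $n^2(3/4)^{n-2}$. The last assertion answers a question of Soroko \cite[Question~1]{Soroko} for these groups.

The plan of recognising the generators and then passing to the Coxeter quotient is the one followed by Vaskou in large type \cite{Vaskou}. For the last step we use Fioravanti's proof of the Twist Conjecture for Coxeter groups \cite{Fio}. Our contribution is to recognise the generators without any non-positively curved geometry inside the cliques of $\Gamma$. We show that the parabolic subgroups on maximal cliques are parabolic for both presentations, and then intersect their conjugates. The resulting subgroups play the role of the finite continuations of Franzsen, Howlett, and M\"uhlherr \cite{FHM}.

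\subsection*{Acylindrical hyperbolicity of automorphism groups.}
Genevois asked whether the automorphism group of a finitely generated acylindrically hyperbolic group is acylindrically hyperbolic \cite[Question~1.1]{Gen19}. When $\Gamma$ is not complete, $A_\Gamma$ is acylindrically hyperbolic exactly when $\Gamma$ is irreducible \cite{KO}. We answer the question for all these groups.

\begin{thmintro}[see Section~\ref{sec:AH}]\label{thmC}
Let $\Gamma$ be a non-complete labelled graph. Then $\Aut(A_\Gamma)$ is acylindrically hyperbolic if and only if $\Gamma$ is irreducible.
\end{thmintro}

This was known for disconnected graphs \cite{GH}, for right-angled Artin groups \cite{Gen24}, and in the presence of a separating vertex \cite{JMS}. In place of the invariant tree used in \cite{JMS}, we build finitely many hyperbolic graphs which are permuted by $\Aut(A_\Gamma)$. As in \cite{JMS}, it follows that irreducible Artin groups on non-complete graphs have infinite simple characteristic quotients \cite{CFF} and infinitely many linearly independent $\Aut$-invariant homogeneous quasimorphisms \cite{FFW}.

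\subsection*{Twisted conjugacy.}
For an automorphism $\phi$ of a group $G$, let $R(\phi)$ be the number of orbits of the action $k\cdot g=kg\phi(k)^{-1}$ of $G$ on itself. The group has \emph{property $R_\infty$} if $R(\phi)$ is always infinite. This property has been established for several families of Artin groups; see \cite{JMS,Soroko} and the references there. A separate argument settles all cases.

\begin{thmintro}[see Section~\ref{sec:R}]\label{thmD}
An Artin group has property $R_\infty$ if and only if it is not Abelian.
\end{thmintro}

\subsection*{Recent results we rely on.}
Theorems~\ref{thmA} and~\ref{thmC} use the parabolic intersection theorem \cite{OAIpar}, and the torsion-freeness of Artin groups, which follows from the $K(\pi,1)$ theorem \cite{OAIkpi}. These works and \cite{Fio} are recent preprints. The statements we need are Theorems~\ref{thm:inputs} and~\ref{thm:Fio}. Theorem~\ref{thmD} is independent of them.

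\subsection*{Future directions.}
Theorems~\ref{thmA} and~\ref{thmC} do not cover complete graphs on two or more vertices, although we show that completeness is an isomorphism invariant (Corollary~\ref{cor:factors}). Nor do we classify Artin groups with generalised leaves. There the last assertion of Theorem~\ref{thmA} can fail, as it does for free groups, and a braided generalised leaf may carry any irreducible Artin group on a complete graph.

\subsection*{Organisation of the paper}
Section~\ref{sec:background} collects facts on parabolic subgroups. In Section~\ref{sec:trees} we compare the visual splittings of two Artin presentations of one group. Theorems~\ref{thmA}, \ref{thmC}, and~\ref{thmD} are then proved in Sections~\ref{sec:iso}, \ref{sec:AH}, and~\ref{sec:R}, which are independent of one another.

\section{Background}\label{sec:background}

\begin{notation}
Put $A=A_\Gamma$ and $W=W_\Gamma$. We write $\bar g\in W$ for the image of $g\in A$, and call $g$ \emph{pure} if $\bar g=1$. The subgroups generated by $U\subseteq S$ are $A_U$ and $W_U$, and their conjugates are \emph{parabolic of rank $|U|$}. The rank is well defined, being the dimension of the span of the corresponding roots in the geometric representation of $W$. The simple roots are denoted $\alpha_s$.

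The link $\lk(s)$ is the set of neighbours of $s$ in $\Gamma$, and $\st(s)=\lk(s)\cup\{s\}$. Cliques may be empty. We write $U_1*U_2$ for $U_1\cup U_2$, and call it a \emph{join}, when the two sets are disjoint and each vertex of one is adjacent to each vertex of the other. Finally, we set
\[U^\circ=\{s\in U\mid U\not\subseteq\st(s)\}.\]
Thus $U$ is the join of $U^\circ$ and a clique, and $U^{\circ\circ}=U^\circ$.
\end{notation}

The endpoints $a,b$ of an edge with odd label are conjugate in $\langle a,b\rangle$, and the abelianisation of $A$ is free Abelian on the odd components.

\begin{thm}\label{thm:inputs}
The following hold for every labelled graph.
\begin{enumerate}
\item\label{i:vdl} $A_U$ is the Artin group of the subgraph induced by $U$, and $A_U\cap A_V=A_{U\cap V}$ \cite{vdL}.
\item\label{i:BP} A parabolic subgroup contained in $A_U$ is conjugate, inside $A_U$, to $A_V$ for some $V\subseteq U$ \cite[Theorem~1.1]{BP}.
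\item\label{i:Deo} If $W_U$ and $W_V$ are conjugate and $U\ne V$, then for some $t\notin U$ the irreducible component of $U\cup\{t\}$ containing $t$ generates a finite subgroup of $W$ \cite[Proposition~5.5]{Deo}.
\item\label{i:int} Arbitrary intersections of parabolic subgroups of $A$ are parabolic \cite{OAIpar}.
\item\label{i:mal} If $\Gamma$ is irreducible and not complete, every proper parabolic subgroup of $A$ intersects one of its conjugates trivially \cite{OAIpar}.
\item\label{i:tf} $A$ is torsion-free \cite{OAIkpi}.
\end{enumerate}
\end{thm}

By \eqref{i:BP}, a proper inclusion of parabolic subgroups increases the rank. By \eqref{i:int}, every subset $H\subseteq A$ lies in a smallest parabolic subgroup $\Pc(H)$.

We shall use the retraction $\rho=\rho_U\colon A\to A_U$ of \cite{GP} and \cite[Proposition~2.3]{BP}, which is a well-defined map of sets given as follows. Let $g=s_1^{\epsilon_1}\cdots s_k^{\epsilon_k}$, with $\epsilon_i=\pm1$. Write $\bar s_1\cdots\bar s_i=u_iv_i$, where $u_i\in W_U$ and $v_i$ is the shortest element of $W_Uv_i$. Either $u_i=u_{i-1}$, or $v_i=v_{i-1}$ and $u_i=u_{i-1}\bar t_i$ for some $t_i\in U$. One obtains $\rho(g)$ by deleting the $i$-th letter in the first case, and replacing it by $t_i^{\epsilon_i}$ in the second.

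\begin{lemma}\label{lem:retraction}
If $\bar g$ normalises $W_U$, there is a label-preserving permutation $\sigma_g$ of $U$ such that $\rho(gh)=\rho(g)\sigma_g(\rho(h))$ for all $h\in A$. The map $g\mapsto\sigma_g$ is a homomorphism. On the preimage of $W_U$, we have $\sigma_g=1$ and $\overline{\rho(g)}=\bar g$, and $\rho$ sends conjugates of vertices to $A_U$-conjugates of vertices of $U$.
\end{lemma}

\begin{proof}
The normaliser of $W_U$ is the semidirect product of $W_U$ and the stabiliser of the set $\{\alpha_t\mid t\in U\}$. Write $\bar g=un$ accordingly, and let $\sigma_g$ be the permutation induced by $n$. An element $v$ is shortest in $W_Uv$ if and only if the roots $v^{-1}\alpha_t$, for $t\in U$, are all positive, and then the same holds for $nv$. Hence the decomposition of $\bar g u_iv_i$ is $(u\,nu_in^{-1})(nv_i)$, which gives the formula.

Only the last assertion still needs proof. If $r=gsg^{-1}$ and $\bar r\in W_U$, then $W_U\bar g\bar s=W_U\bar g$. So the letter $s$ is replaced by some $t\in U$, and the suffix $g^{-1}$ retraces the cosets visited by $g$. Thus $\rho(r)=\rho(g)t\rho(g)^{-1}$.
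\end{proof}

\begin{cor}\label{cor:roots}
Let $P\le A$ be parabolic. Its normaliser splits as $\Nor(P)=P\rtimes Y$, where the image of $Y$ in $\Aut(P)$ is finite. Moreover, if $g^n\in P$ for some $n\ne0$, then $g\in P$.
\end{cor}

\begin{proof}
We may assume that $P=A_U$. Let $\Sigma$ be the group of label-preserving permutations of $U$. Then $g\mapsto(\rho(g),\sigma_g)$ is a homomorphism $\Nor(P)\to P\rtimes\Sigma$ which is the identity on $P$. The preimage $Y$ of $\Sigma$ is a complement to $P$, and $y\in Y$ acts on $P$ as $\sigma_y$. In particular $\Nor(P)/P$ is torsion-free. The second assertion follows by applying this to $\Pc(g^n)$, which is normalised by $g$.
\end{proof}

\begin{lemma}\label{lem:normalise}
Let $K\subseteq S$ and $t\in S-K$.
\begin{enumerate}
\item\label{n:1} If $t$ normalises $A_K$, then $m_{tu}=2$ for all $u\in K$. Hence a parabolic subgroup which is normal in $A_U$ is generated by a union of irreducible components of $U$.
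\item\label{n:2} Let $a\in K$ and $3\le m=m_{at}<\infty$. If $(at)^m$ normalises $A_K$, then $m_{au}=m_{tu}=2$ for all $u\in K-\{a\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If a reflection preserves a subspace which does not contain its root, then the root is orthogonal to the subspace. Applying this to $\bar t$ and the span of $\{\alpha_u\mid u\in K\}$ proves \eqref{n:1}, in view of Theorem~\ref{thm:inputs}\eqref{i:BP}.

For \eqref{n:2}, let $\mathcal R$ be the set of reflections of $W$, and let $\Z[\mathcal R]$ be the permutation module with basis $(e_r)$. Sending $s$ to $(e_{\bar s},\bar s)$ defines a homomorphism $A\to\Z[\mathcal R]\rtimes W$. It restricts to an equivariant homomorphism $\nu$ from the pure subgroup to $\Z[\mathcal R]$. The element $z=(at)^m$ is pure, and $\nu(z)$ is twice the sum of the $e_r$ with $r\in\mathcal R\cap W_{\{a,t\}}$.

By the previous proof, $y=\rho_K(z)^{-1}z$ centralises $A_K$, so $\nu(y)$ is $W_K$-invariant. As $\nu(\rho_K(z))$ is supported in $W_K$, the part of the support of $\nu(y)$ outside $W_K$ consists of the $m-1\ge2$ reflections of $W_{\{a,t\}}$ other than $\bar a$. Therefore $W_K$ preserves the span of their roots, which is the plane spanned by $\alpha_a$ and $\alpha_t$. The first sentence of the proof now applies to each $u\in K-\{a\}$.
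\end{proof}

\section{Visual splittings and isomorphisms}\label{sec:trees}

For $s\in S$, let $T_s$ be the Bass--Serre tree of the possibly trivial splitting
\[A=A_{S-\{s\}}*_{A_{\lk(s)}}A_{\st(s)}.\]
The pointwise stabiliser of any set of vertices of $T_s$ is parabolic. By Corollary~\ref{cor:roots}, $\Fix(g^n)=\Fix(g)$ for all $g\in A$ and $n\ne0$. In particular, no element acts on a line as a reflection. Since $A_{\lk(s)}\le A_{S-\{t\}}$ for $t\notin\lk(s)$, we also have:
\begin{equation}\label{eq:edge}
\text{a subgroup fixing an edge of $T_s$ is elliptic on $T_t$ for every $t\notin\lk(s)$.}
\end{equation}
We refer to \cite{Serre} for actions on trees. We shall often use that finitely many pairwise intersecting subtrees have a common point. An action is \emph{lineal} if it translates non-trivially along an invariant line, and \emph{non-elementary} if some free subgroup of rank two acts freely.

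\begin{lemma}\label{lem:trichotomy}
The action of any subgroup $H\le A$ on $T_s$ is elliptic, lineal, or non-elementary.
\end{lemma}

\begin{proof}
An action which is not non-elementary preserves a vertex, a line, or an end, and only the last case needs attention. The pointwise stabilisers in $A$ of the rays to a given end form a directed family of parabolic subgroups. Ranks are bounded, so the family has a largest member $P$. This contains all elliptic elements of $H$, and is normalised by $H$. Thus $H$ acts on the subtree $\Fix(P)$ through $H/(H\cap P)$, which embeds in $\Z$ by the signed translation length towards the end.
\end{proof}

In a lineal action elliptic elements fix the line pointwise, so a group generated by elliptic elements is never lineal.

\begin{defn}
The \emph{essential support} $\ess(H)$ of $H\le A$ is the set of $s\in S$ such that $H$ is non-elementary on $T_s$.
\end{defn}

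\begin{lemma}\label{lem:support}
Let $H\le A$.
\begin{enumerate}
\item\label{s:1} If $\Pc(H)$ is conjugate to $A_V$, then $H$ is elliptic on $T_s$ if and only if $s\notin V^\circ$. Moreover $\ess(A_V)=V^\circ$.
\item\label{s:2} We have $\ess(H)=\ess([H,H])=\ess(\Pc([H,H]))$. In particular $\ess(H)^\circ=\ess(H)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that $\Pc(H)=A_V$. If $s\notin V^\circ$, then $A_V$ fixes an endpoint of the base edge $e$ of $T_s$. Conversely, suppose that $s\in V$ and that $H$ is elliptic on $T_s$. Then $H$ fixes a vertex of the subtree $A_V\cdot e$, so it lies in an $A_V$-conjugate of $A_{V-\{s\}}$ or of $A_{V\cap\st(s)}$. The minimality of $\Pc(H)$ forces $V\subseteq\st(s)$. As $A_V$ is generated by elliptic elements, \eqref{s:1} follows. By Lemma~\ref{lem:trichotomy}, $[H,H]$ is non-elementary on $T_s$ if $s\in\ess(H)$, and elliptic otherwise. So \eqref{s:1} implies \eqref{s:2}.
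\end{proof}

\begin{lemma}\label{lem:maxclique}
Let $M$ be a maximal clique, and let $A_M\le H\le A$. If $H$ normalises $A_M$, or if $\ess(H)=\emptyset$, then $H=A_M$.
\end{lemma}

\begin{proof}
By items \eqref{i:BP} and \eqref{i:Deo} of Theorem~\ref{thm:inputs}, if $A_M$ is conjugate into $A_V$ then $M\subseteq V$. Since $M$ lies in no link, $A_M$ fixes no edge of any $T_s$, and so fixes exactly one vertex. Under either hypothesis, it follows that $H$ is elliptic on every $T_s$. Then $\Pc(H)$ is conjugate to $A_V$ for a clique $V$. Hence $V=M$, and $\Pc(H)=A_M$ by comparing ranks.
\end{proof}

The next lemma allows us to compare different presentations.

\begin{lemma}\label{lem:dihedral}
Let $a,b\in A$ be any elements satisfying an Artin relation of length $m<\infty$. If $a$ is loxodromic on $T_s$, then $b$ preserves its axis. If $a$ and $b$ are elliptic on $T_s$, they have a common fixed vertex.
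\end{lemma}

\begin{proof}
It is enough to show that $\langle a,b\rangle$ is elliptic or lineal. The element $z=(ab)^m$ is central in this group. If $z$ is loxodromic, its axis is invariant. Otherwise $\Fix(z)=\Fix(ab)$ is an invariant subtree on which $ab$ acts trivially, so $\langle a,b\rangle$ acts on it through a cyclic group.
\end{proof}

\begin{notation}\label{not:two}
Suppose that $A=A_\Gamma=A_{\Gamma'}$ has two Artin generating sets $S$ and $S'$. Primes denote the objects attached to $S'$, such as $A'_V$, $T'_s$, $\Pc'$, and $\ess'$. For $U\subseteq S$ and $V\subseteq S'$ we put
\[f(U)=\ess'(A_U)\subseteq S',\qquad f'(V)=\ess(A'_V)\subseteq S.\]
\end{notation}

\begin{prop}\label{prop:f}
The map $f$ has the following properties, and symmetrically so does $f'$.
\begin{enumerate}
\item\label{f:1} $f(U)$ is empty if $U$ is a clique, and contains two non-adjacent vertices otherwise.
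\item\label{f:2} $f(U_1*U_2)=f(U_1)*f(U_2)$.
\item\label{f:3} $\ess'(H)\subseteq f(\ess(H))$ for every $H\le A$.
\item\label{f:4} $U^\circ\subseteq f'(f(U))$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $s\in S'$ and consider the action on $T'_s$. We use Lemma~\ref{lem:dihedral} throughout. If $U$ is a clique, then either all its vertices are elliptic and have a common fixed point, or $A_U$ preserves the axis of one of them. So $f(U)=\emptyset$.

For \eqref{f:2}, suppose first that $s\in f(U_1)$. Every $b\in U_2$ is elliptic, since otherwise $A_{U_1}$ would preserve its axis. If some vertex of $U_1$ is loxodromic, then every $b\in U_2$ fixes its axis pointwise. If not, two vertices of $U_1$ have disjoint fixed subtrees, and every $b\in U_2$ fixes the segment between these. In both cases $A_{U_2}$ fixes an edge, so $f(U_2)\subseteq\lk(s)$ by \eqref{eq:edge}. Thus $f(U_1)$ and $f(U_2)$ form a join, which is contained in $f(U_1*U_2)$.

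Suppose now that $s\notin f(U_1)\cup f(U_2)$. If a vertex of $U_1\cup U_2$ is loxodromic, both $A_{U_1}$ and $A_{U_2}$ preserve its axis. Otherwise both groups are elliptic, and the fixed subtrees of the vertices of $U_1\cup U_2$ intersect pairwise. Either way $s\notin f(U_1*U_2)$.

For \eqref{f:3}, Lemma~\ref{lem:support} shows that $[H,H]$ is conjugate into $A_V$, where $V$ is the join of $\ess(H)$ and a clique. Hence $\ess'(H)=\ess'([H,H])\subseteq f(V)=f(\ess(H))$. Exchanging $S$ and $S'$ and taking $H=A_U$ gives \eqref{f:4}. So $f(U)\ne\emptyset$ when $U$ is not a clique, and \eqref{f:1} follows because $f(U)^\circ=f(U)$.
\end{proof}

There is a unique decomposition $S^\circ=J_1*\dots*J_r$ into non-empty sets which are not joins of two non-empty sets. We call the $J_i$ the \emph{join factors} of $\Gamma$. They are the connected components, other than single vertices, of the complement graph.

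\begin{cor}\label{cor:factors}
The map $f$ induces a bijection between the join factors of $\Gamma$ and those of $\Gamma'$. In particular, $\Gamma$ is complete if and only if $\Gamma'$ is.
\end{cor}

\begin{proof}
We have $(S')^\circ=f(S)=f(J_1)*\dots*f(J_r)$, and no term is empty. So $\Gamma'$ has at least $r$ join factors. By symmetry it has exactly $r$, and they are the $f(J_i)$.
\end{proof}

\section{The isomorphism problem}\label{sec:iso}

Throughout this Section we use Notation~\ref{not:two}, and assume that $\Gamma$ has no generalised leaves. Nothing is assumed about $\Gamma'$.

\subsection{Isomorphism invariance of maximal clique parabolics}
Call a subgroup \emph{biparabolic} if it is parabolic with respect to both $S$ and $S'$.

\begin{prop}\label{prop:cliques}
For every maximal clique $M$ of $\Gamma$, the subgroup $A_M$ is biparabolic.
\end{prop}

\begin{proof}
It is enough to show that every vertex of $\Gamma$ is elliptic on every $T'_s$. Indeed, $A_M$ is then elliptic on all these trees by Lemma~\ref{lem:dihedral}, so $\Pc'(A_M)$ is conjugate to $A'_V$ for a clique $V$. Thus $\ess(\Pc'(A_M))=f'(V)=\emptyset$, and Lemma~\ref{lem:maxclique} gives $\Pc'(A_M)=A_M$.

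Towards a contradiction, let $a\in S$ be loxodromic on $T'_s$, with axis $\ell$. Let $H\subseteq S$ be the connected component of $a$ in the subgraph induced by the vertices which are loxodromic on $T'_s$, and let $N$ be the union of the stars of the vertices of $H$. By Lemma~\ref{lem:dihedral}, all vertices of $H$ have axis $\ell$, and $A_N$ lies in the stabiliser $E$ of $\ell$.

The pointwise stabiliser $P$ of $\ell$ is $S'$-parabolic, and $E/P\cong\Z$. By Corollary~\ref{cor:roots}, $E=P\rtimes\Z$, where the generator acts on $P$ with finite order. So the centre of $E$ contains a loxodromic element $y$. Let $M_0\subseteq N$ be a maximal clique of $\Gamma$ containing $a$. Since $y$ centralises $A_{M_0}$, it belongs to $A_{M_0}$ by Lemma~\ref{lem:maxclique}. Hence $\Pc(y)$ lies in $A_{M_0}$ and is normal in $A_N$. By Lemma~\ref{lem:normalise}\eqref{n:1}, $\Pc(y)=A_K$, where $K\subseteq M_0$ is a union of irreducible components of $N$.

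As $y$ translates along $\ell$, so does some $u\in K$. Then $u\in H$, and the odd component $O$ of $u$ lies in $H$ because its vertices are conjugate. Thus $\st(O)\subseteq N$, and the irreducible component of $\st(O)$ containing $O$ lies in the clique $K$. Since $O$ is not a generalised leaf, this component is $\{u\}$, and $u$ is not dominated. In particular $L=\lk(u)$ satisfies $L^\circ=L$.

By Lemma~\ref{lem:support}\eqref{s:1}, $u$ is also loxodromic on $T'_t$ for some $t\in S'-\st(s)$. The group $A_L$ preserves the axes of $u$ in $T'_s$ and $T'_t$, so $[A_L,A_L]$ fixes an edge in each tree. By \eqref{eq:edge}, the sets $\{s,t\}$ and $f(L)$ form a join. By Proposition~\ref{prop:f}, so do $f'(\{s,t\})$ and $f'(f(L))\supseteq L$, and the first of these has at least two elements. Therefore $L\subseteq\lk(v)$ for some $v\ne u$, so $u$ is dominated. This is the required contradiction.
\end{proof}

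\subsection{Recognising the generators}

\begin{prop}\label{prop:generators}
Let $O$ be an odd component of $\Gamma$. There are $a\in O$ and $z\in A_{S-O}$ such that $z$ commutes with $\st(O)$, and $az$ is conjugate to an element of $S'$ or to its inverse. If $a$ is not dominated, then $z=1$.
\end{prop}

\begin{proof}
Biparabolic subgroups are closed under intersection and conjugation. Hence each $g\in A$ lies in a smallest one, $B(g)$, and $B(hgh^{-1})=hB(g)h^{-1}$. By Theorem~\ref{thm:inputs}\eqref{i:BP}, a rank one parabolic and a parabolic containing it can be made standard by a single conjugation. So there is $a\in O$ such that $B(a)=A_K$ for some $K\ni a$. By Proposition~\ref{prop:cliques}, $K$ is a clique. Put $K_0=K-\{a\}$.

The centraliser of $a$ normalises $B(a)$. Lemma~\ref{lem:normalise} therefore gives the following, for every $t\in\lk(a)-K$:
\begin{itemize}
\item[(i)] if $m_{at}=2$, then $t$ commutes with $K$;
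\item[(ii)] if $m_{at}\ge3$, then both $a$ and $t$ commute with $K_0$.
\end{itemize}

\medskip\noindent\textbf{Case I: $a$ does not commute with $K_0$.} Then (ii) never occurs, so $\lk(a)-K$ commutes with $K$. If $b$ is joined to $a$ by an odd edge, then $b\in K$ and $b$ is conjugate to $a$ in $A_K$. So $B(b)=A_K$, and $b$ also falls under Case~I, since it does not commute with $a$. By induction $O\subseteq K$, and $\st(O)-K$ commutes with $K$. Thus $O$ is a braided generalised leaf, and this case does not arise.

\medskip\noindent\textbf{Case II: $a$ commutes with $K_0$.} By (i) and (ii), $K_0$ commutes with $\st(a)-K_0$. If $b$ is joined to $a$ by an odd edge, then $b\notin K_0$, and $\langle a,b\rangle$ centralises $A_{K_0}$. Conjugating $a$ to $b$ in this subgroup gives $B(b)=A_{K_0\cup\{b\}}$. By induction, $K_0$ is disjoint from $O$ and commutes with $\st(O)-K_0$. So the centre of $A_{K_0}$ lies in $A_{S-O}$ and commutes with $\st(O)$.

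We claim that $A_{K_0}$ is biparabolic. This is clear if $K_0$ is empty. Otherwise $a$ is dominated by any vertex of $K_0$. As $O$ is not a toral generalised leaf, some $t\in\lk(a)$ has $m_{at}\ge3$. This vertex lies outside $K$, centralises $A_{K_0}$, and does not normalise $A_K$. Comparing ranks, we get $A_K\cap tA_Kt^{-1}=A_{K_0}$, which proves the claim.

Now $A_{K_0}$ is normal in $A_K=A_{K_0}\times\langle a\rangle$, and both groups are $S'$-parabolic. By Lemma~\ref{lem:normalise}\eqref{n:1} applied to $S'$, we have $A_K=A_{K_0}\times Q$ for an $S'$-parabolic $Q$. Being infinite cyclic, $Q$ is generated by a conjugate $r$ of an element of $S'$. Then $r^{\pm1}=az$ for some $z$ in the centre of $A_{K_0}$, as required.
\end{proof}

\subsection{Passing to the Coxeter group}

\begin{thm}[{\cite{Fio}}]\label{thm:Fio}
Let $S_1$ and $S_2$ be finite Coxeter generating sets of a group. Suppose that every subset of $S_1$ with at most two elements which generates a finite subgroup is conjugate to a subset of $S_2$. Then the labelled graphs of $S_1$ and $S_2$ are twist equivalent.
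\end{thm}

\begin{proof}[Proof of Theorem~\ref{thmA}]
One implication is proved in \cite{BMMN}. For the other, identify $A_\Gamma$ with $A_{\Gamma'}$ by the given isomorphism. Let $O$ and $z$ be as in Proposition~\ref{prop:generators}. Multiplying the vertices of $O$ by $z$ respects the defining relations, and multiplying by $z^{-1}$ gives the inverse map. We replace $S$ by its image under this transvection, which leaves $S-O$ unchanged. After doing so for each odd component in turn, every element of $S$ is conjugate to an element of $S'$ or to its inverse. This proves the last assertion of the Theorem.

Since $S$ generates the abelianisation, every odd component of $\Gamma'$ occurs in this way. Hence the squares of the elements of $S$ and of $S'$ have the same normal closure. So the two sets project to Coxeter generating sets of one group $W$, with the same reflections. By Theorem~\ref{thm:Fio}, it remains to show that, for each edge $\{a,b\}$ of $\Gamma$, the pair $\{\bar a,\bar b\}$ is conjugate into the image of $S'$.

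A finite subgroup generated by two distinct reflections lies in a finite parabolic subgroup of rank two. Using this first for $S'$ and then for $S$, and comparing ranks, we see that $\langle\bar a,\bar b\rangle$ is $S'$-parabolic of rank two. After conjugating $S'$, it equals $\langle\bar s,\bar t\rangle$, where $s,t\in S'$ and $m_{st}=m_{ab}=m$. If $m=2$, this group contains only two reflections and we are done.

Let $m\ge3$, and let $D=\langle s,t\rangle\le A$. Denote by $x,y\in D$ the images of $a,b$ under the retraction onto $D$. By Lemma~\ref{lem:retraction}, they satisfy the Artin relation of length $m$, project to $\bar a$ and $\bar b$, and have exponent sum $\pm1$. The centre $Z$ of $D$ is generated by a power of $st$. If $m$ is even, $D/Z\cong\Z*\Z/\frac m2\Z$, with finite factor generated by $st$. If $m$ is odd, $D/Z\cong\Z/2\Z*\Z/m\Z$, with factors generated by $\Delta=sts\cdots$ ($m$ letters) and by $st$, and $Z=\langle\Delta^2\rangle$.

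The elements $x$ and $y$ do not commute modulo $Z$. Indeed, a central commutator would be trivial, having exponent sum zero, whereas $\bar a$ and $\bar b$ do not commute. Both elements centralise $(xy)^m$, and non-trivial elements of $D/Z$ have cyclic centralisers. So $(xy)^m\in Z$, and $xy$ is conjugate to a power of $st$ or of $\Delta$. As $xy$ is non-trivial with exponent sum $0$ or $\pm2$, it is conjugate in $D$ to $(st)^{\pm1}$. Thus $\bar a\bar b$ is a rotation of angle $\pm2\pi/m$ in $\langle\bar s,\bar t\rangle$, and $\{\bar a,\bar b\}$ is conjugate to $\{\bar s,\bar t\}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corB}]
In case (1) the only odd component is $S$, which is not a clique. In case (2), observe that every vertex of a generalised leaf is dominated. So Theorem~\ref{thmA} applies in both cases. Moreover $z=1$ in Proposition~\ref{prop:generators}, so every automorphism sends vertices to conjugates of vertices or of their inverses, and therefore preserves the pure subgroup.
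\end{proof}

\section{Acylindrical hyperbolicity of automorphism groups}\label{sec:AH}

A loxodromic element $w$ of a group acting on a hyperbolic space is \emph{WPD} if, for every point $x$ and every $\epsilon$, there is $M$ such that only finitely many elements move both $x$ and $w^Mx$ by at most $\epsilon$. A group is acylindrically hyperbolic if and only if it is not virtually cyclic and has an action with such an element \cite[Theorem~1.2]{Osin}. We use the following standard facts \cite[Proposition~6]{BF}, \cite[Section~6.1]{DGO}. The commensurator of $\langle w\rangle$ is virtually cyclic. A loxodromic element sharing an endpoint with $w$ has a common power with it. Among finitely many conjugacy classes of WPD elements, any two elements without a common power have quasi-axes with uniformly bounded projections to each other.

\begin{notation}\label{not:AH}
Until the proof of Theorem~\ref{thmC}, the graph $\Gamma$ is connected, irreducible, and not complete, with join factors $J_1,\dots,J_r$. We fix an edge of $\Gamma$ with largest label, and denote by $o$ the subgroup it generates.
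\end{notation}

For $s\in S^\circ$ the action of $A$ on $T_s$ is minimal and non-elementary. So the centre acts trivially, and is trivial by Theorem~\ref{thm:inputs}\eqref{i:mal}. This does not use connectedness. We identify $A$ with $\Inn(A)$.

\subsection{Background on the clique-cube complex}
The \emph{clique-cube complex} $X$ has a vertex for each coset $gA_U$ with $U$ a clique, and a cube for each interval in the poset of these cosets. It is a CAT(0) cube complex \cite{GP,CMW}. The edge from $gA_U$ to $gA_{U\cup\{s\}}$ has \emph{type} $s$, and so do the dual hyperplane and its two halfspaces. Crossing hyperplanes have distinct, adjacent types.

Define $p_s\colon X\to T_s$ by sending $gA_U$ to $gA_{\st(s)}$ if $s\in U$, and to $gA_{S-\{s\}}$ otherwise. The preimage of the midpoint of an edge is a copy of the clique-cube complex of $\lk(s)$, hence a single hyperplane. So $p_s$ identifies the hyperplanes and halfspaces of type $s$ with the edges and half-trees of $T_s$. For vertices $x,y$, let $D(x,y)$ be the set of types of the hyperplanes separating them, and let $I(x,y)$ be the set of vertices on combinatorial geodesics between them. We write $\mu$ for the median, and $x_0$ for the vertex $A_\emptyset$.

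\subsection{Invariant hyperbolic graphs}

\begin{defn}
A set $V\subseteq S$ is \emph{$i$-small} if $V^\circ\cap J_i$ is empty or lies in a join $U_1*U_2\subseteq J_i$ of two sets which are not cliques. A subgroup $H$ is \emph{$i$-small} if $\ess(H)$ is.

Let $Y_i$ be the graph whose vertices are the non-trivial subgroups of non-cyclic $i$-small subgroups, two vertices being adjacent when they intersect non-trivially. Let $Z_i$ be the subgraph induced by the non-trivial $i$-small parabolics.
\end{defn}

Subsets of $i$-small sets are $i$-small, and $J_i$ is not $i$-small. Rank one parabolics are vertices of $Y_i$, because every vertex of $\Gamma$ lies on an edge. The standard parabolics in $Z_i$ span a connected subgraph, as $\Gamma$ is connected, and each generator fixes one of them. So $Z_i$ is connected, with finitely many $A$-orbits of vertices. The subgroup $o$ is a vertex of every $Z_i$.

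\begin{lemma}\label{lem:invariant}
The group $\Aut(A)$ acts on the disjoint union $Y_1\sqcup\dots\sqcup Y_r$ by graph automorphisms, permuting the $Y_i$ and extending the conjugation action of $A$.
\end{lemma}

\begin{proof}
For $\phi\in\Aut(A)$, apply Section~\ref{sec:trees} to the generating sets $\phi(S)$ and $S$, and put $f_\phi(U)=\ess(\phi(A_U))$. By Corollary~\ref{cor:factors}, $f_\phi(J_i)=J_{\phi\cdot i}$ for a permutation $i\mapsto\phi\cdot i$. By Proposition~\ref{prop:f}\eqref{f:3}, $\ess(\phi(H))\subseteq f_\phi(\ess(H))$ for all $H$. Taking $H=\psi(A_{J_i})$ shows that these permutations define an action. Together with Proposition~\ref{prop:f}\eqref{f:2}, the same inclusion gives
\[\ess(\phi(H))\cap J_{\phi\cdot i}\subseteq f_\phi(\ess(H)\cap J_i).\]
Since $f_\phi$ sends a join of two non-cliques to another such join, $\phi$ sends $i$-small subgroups to $(\phi\cdot i)$-small subgroups.
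\end{proof}

For the rest of this Subsection we fix $i$ and drop it from the notation. Put $\ess_J(H)=\ess(H)\cap J$. Every vertex of this set has a non-neighbour in it. So, whenever $\ess_J(H)$ is a join of two non-empty sets, neither is a clique and $H$ is small. By Lemma~\ref{lem:support}, $\ess_J(\Pc(H))$ is the set of $s\in J$ such that $H$ is not elliptic on $T_s$.

\begin{lemma}\label{lem:YZ}
The graph $Y$ is connected, and the inclusion $Z\to Y$ is a quasi-isometry.
\end{lemma}

\begin{proof}
\textbf{Step 1.} \emph{Every non-cyclic small subgroup $H$ normalises a small parabolic which intersects it non-trivially.} If $H$ is not Abelian, take $\Pc([H,H])$. Suppose that $H$ is Abelian. For $s\in U=\ess_J(\Pc(H))$, the action of $H$ on $T_s$ is lineal, and we let $H_s$ be the kernel of the action on the line. By \eqref{eq:edge}, $H_s=H_t$ whenever $s,t\in U$ are not adjacent. Thus, if $U$ is empty or the $H_s$ are not all equal, $\Pc(H)$ is small. Otherwise the common kernel is non-trivial, as $H$ is not cyclic, and is elliptic on $T_s$ for all $s\in J$. We then take its parabolic closure.

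\medskip\noindent\textbf{Step 2.} \emph{If $h\ne1$ normalises two vertices $P_1,P_2$ of $Z$, then $d_Z(P_1,P_2)\le3$.} Let $U_k=\ess_J(P_k)$, and let $L$ be the set of $s\in J$ such that $h$ is loxodromic on $T_s$. For $s\in J-U_k$, the subtree $\Fix(P_k)\subseteq T_s$ is $h$-invariant, so it contains the axis or a fixed point of $h$. Setting $Q_k=\Pc(\langle P_k,h\rangle)$ and using \eqref{eq:edge}, we obtain
\[\ess_J(Q_k)=U_k*(L-U_k).\]
If $U_k\ne\emptyset$ this set is small, and hence so is $L$. If $U_k=\emptyset$ it equals $L$. Therefore, when $L$ is small, $P_1,Q_1,Q_2,P_2$ is a path in $Z$.

When $L$ is not small, we have $U_1=U_2=\emptyset$, and $Q=\Pc(P_1\cup P_2)$ fixes the axis of $h$ in $T_s$ for every $s\in L$. So $\ess_J(Q)$ and $L$ form a join. As $L$ is not small, $\ess_J(Q)$ is empty, and $P_1,Q,P_2$ is a path in $Z$.

\medskip
By Step~1, each vertex $H$ of $Y$ normalises a vertex $q(H)$ of $Z$ at distance at most $2$ from it, and we may take $q$ to be the identity on $Z$. By Step~2, $q$ is $3$-Lipschitz.
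\end{proof}

The next argument follows Genevois' method of coning off cube complexes \cite{Gen21}. For a vertex $x$ of $X$, let $G_x$ be the intersection of the stabilisers of the $p_s(x)$, for $s\in J$. This is a small parabolic. Let $\widehat X$ be the graph on the vertices of $X$ in which $x$ and $y$ are adjacent if
\[\text{(a) $D(x,y)$ is small,}\qquad\text{or}\qquad\text{(b) $G_x\cap G_y\ne1$.}\]

\begin{prop}\label{prop:hyperbolic}
The graph $\widehat X$ is hyperbolic, and each $I(x,y)$ is at uniformly bounded Hausdorff distance from any $\widehat X$-geodesic joining $x$ to $y$. The map $gx_0\mapsto g\cdot o$ extends to a quasi-isometry $\widehat X\to Y$. In particular, $Y$ is hyperbolic.
\end{prop}

\begin{proof}
The sets $I(x,y)$ span connected subgraphs of $\widehat X$. By \cite[Proposition~3.1]{Bow}, the first assertion follows once we check that $I(x,y)$ has diameter at most $1$ when $x,y$ are adjacent, and that it always lies in the $1$-neighbourhood of $I(x,z)\cup I(z,y)$.

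The first condition holds because (a) and (b) pass from $x,y$ to any two vertices of $I(x,y)$. For the second, let $v\in I(x,y)$, and put $v_1=\mu(x,z,v)$ and $v_2=\mu(y,z,v)$. A hyperplane separating $v$ from $v_1$ separates $\{v,y\}$ from $\{x,z\}$, and one separating $v$ from $v_2$ separates $\{v,x\}$ from $\{y,z\}$. Two such hyperplanes cross, so $D(v,v_1)\cap J$ and $D(v,v_2)\cap J$ form a join. Hence at least one of $D(v,v_1)$ and $D(v,v_2)$ is small, as required.

Both $\widehat X$ and $Z$ have finitely many $A$-orbits of vertices. By Lemma~\ref{lem:YZ}, it now suffices to give coarsely equivariant, coarsely Lipschitz maps between them in both directions.

Send $x=gA_U$ to $g\cdot o\in Z$, for some choice of $g$. For small $V$ the orbit $A_V\cdot o$ is bounded, since $A_V$ fixes a vertex of $Z$. In particular the choice of $g$ matters only up to bounded distance. If $G_x\ne1$, it is a vertex of $Z$ uniformly close to $g\cdot o$, which deals with edges of kind (b). For kind (a), put $D=D(x,y)$ and follow a geodesic of $X$ from $x$ to $y$. The cliques occurring along it all contain $U-D$, and their union contains $D$. So $V=D*(U-D)$ has $V^\circ=D^\circ$ and is small, and both cosets $x,y$ lie in $gA_V$. Thus the map is coarsely Lipschitz.

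Conversely, to a vertex $P$ of $Z$, with $U=\ess_J(P)$, we associate
\[F(P)=\{x\mid P\text{ fixes }p_s(x)\text{ for every }s\in J-U\}.\]
Any two vertices $x,y\in F(P)$ are equal or adjacent in $\widehat X$. Indeed, if $U=\emptyset$ then (b) holds. Otherwise \eqref{eq:edge} shows that $D(x,y)\cap J$ lies in a join $U*L\subseteq J$. This join is small, whether or not $L$ is a clique, so (a) holds. Next, $F(A_V)$ contains the vertex $A_{V-V^\circ}$, which is within distance $1$ of $x_0$. Nested parabolics can be made simultaneously standard, so $F(P)$ and $F(P')$ are within distance $2$ when $P'\le P$. As adjacent vertices of $Z$ both contain their intersection, which is a vertex of $Z$, the equivariant map $F$ is coarsely Lipschitz.
\end{proof}

\subsection{Regular elements}
We now restore the index $i$. The following construction is a form of the double skewering of Caprace and Sageev \cite{CS}; compare also \cite{CMW,KO}.

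\begin{defn}
An element $w\in A$ is \emph{regular} if there are halfspaces
\[\h_0\supsetneq\h_1\supsetneq\dots\supsetneq\h_k\supseteq w\h_0\]
with types in $S^\circ$ such that, for every $s\in S^\circ$, two of the $\h_j$ have type $s$ and trivially intersecting stabilisers. We call $(\h_0,\dots,\h_k)$ a \emph{chain} for $w$.
\end{defn}

\begin{lemma}\label{lem:exist}
Regular elements exist.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:inputs}\eqref{i:mal}, for each $s\in S^\circ$ there is a nested pair of halfspaces of type $s$ with trivially intersecting stabilisers. We can arrange translates of these pairs in a chain, and then find $w$, provided that any halfspace $\h$ of type $s\in S^\circ$ has a translate strictly inside any halfspace $\mathfrak k$ of type $t\in S^\circ$.

Suppose that $s=t$. As the action on $T_s$ is minimal and non-elementary, some loxodromic element has its repelling end outside the half-tree of $\h$ and its attracting end in that of $\mathfrak k$. A large power of it is as required.

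If $s\ne t$, it is now enough to find two hyperplanes of types $s$ and $t$ which do not cross, since they bound nested halfspaces. If the hyperplanes corresponding to the edges $A_{\lk(s)}$ and $gA_{\lk(t)}$ cross, then they meet in a square, so these two cosets intersect and $\bar g\in W_{S-\{s\}}W_{S-\{t\}}$. By irreducibility there are distinct vertices $s=s_0,\dots,s_n=t$ such that consecutive ones do not commute. For $g=s_0\cdots s_n$, the element $\bar g$ has a unique reduced expression, which starts with $s$ and ends with $t$. So it is the shortest element of $W_{S-\{s\}}\,\bar g\,W_{S-\{t\}}$, and this double coset is non-trivial.
\end{proof}

\begin{lemma}\label{lem:regular}
A regular element $w$ is loxodromic and WPD for the action of $A$ on each $Y_i$. Moreover, there is a function $n\colon A\to\Z$ such that, for every $i$ and every $g\in A$, the nearest point projection of $g\cdot o$ to $\langle w\rangle\cdot o$ in $Y_i$ is uniformly close to $w^{n(g)}\cdot o$.
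\end{lemma}

\begin{proof}
By Proposition~\ref{prop:hyperbolic} we may work in $\widehat X_i$. Define $\beta(x)=\max\{n\mid x\in w^n\h_0\}$, so that $\beta(wx)=\beta(x)+1$. After translating the chain by a power of $w$, we have $\beta(x_0)=0$. If $\beta(y)\ge\beta(x)+2$, a whole translate of the chain separates $x$ from $y$, so neither (a) nor (b) holds. Thus $\beta$ is $1$-Lipschitz on $\widehat X_i$, and $w$ is loxodromic.

Let $\epsilon$ be a positive integer, and let $M=2\epsilon+2$. If $g\in A$ moves $x_0$ and $w^Mx_0$ by at most $\epsilon$, then the $w^{\epsilon+1}$-translate of the chain separates $gx_0$ from $gw^Mx_0$. So $g^{-1}$ maps this translate into the finite set of halfspaces separating $x_0$ from $w^Mx_0$. As the chain has trivial pointwise stabiliser, there are finitely many such $g$. Hence $w$ is WPD.

We show that the projection of a vertex $x$ to $\langle w\rangle x_0$ is uniformly close to $w^{\beta(x)}x_0$, so that we can take $n(g)=\beta(gx_0)$. We may assume that $\beta(x)=0$. Let $y=w^nx_0$ be a nearest point to $x$. There is nothing to prove if $|n|\le1$. We treat the case $n\ge2$, the other being symmetric. Put $z=w^2x_0$ and $v=\mu(x,y,z)\in I(x,y)$.

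A hyperplane separating $z$ from $v$ separates $z$ from $\{x,y\}$. If it does not separate $z$ from $x_0$, then it crosses the boundaries of both $w\h_0$ and $w^2\h_0$. In that case it crosses hyperplanes of every type in $S^\circ$, so its own type $s$ is not in $S^\circ$. For such $s$ the tree $T_s$ has diameter $2$. Hence $d_X(z,v)\le d_X(z,x_0)+2|S|$. By Proposition~\ref{prop:hyperbolic}, an $\widehat X_i$-geodesic from $x$ to $y$ passes uniformly close to $x_0$. Since $y$ is a nearest point, it is uniformly close to $x_0$.
\end{proof}

\subsection{Application to automorphism groups}
Let $\Aut_0(A)$ be the finite index subgroup of $\Aut(A)$ preserving every $Y_i$. The use of commutators in the next proof comes from \cite{GH}.

\begin{prop}\label{prop:WPD}
Some regular element $w$ is WPD for the action of $\Aut_0(A)$ on each $Y_i$.
\end{prop}

\begin{proof}
Let $u$ be regular, with a chain whose first halfspace $\h_0$ has type $t$. Then $u$ is loxodromic on $T_t$. No element of $A$ sends its attracting end to its repelling end, since by Lemma~\ref{lem:trichotomy} such an element would reflect the axis. In particular, no positive power of $u$ is conjugate to a negative one. As $u$ is WPD for $A$, its two endpoints in $\partial Y_i$ also lie in different $A$-orbits.

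Write $S=\{s_1,\dots,s_k\}$. For a large integer $N$, put
\[g_j=u^Ns_1\,u^Ns_2\cdots u^Ns_j\quad(0\le j\le k),\qquad w=g_k.\]
By the previous paragraph, there is $n$ such that $s_ju^n\h_0\subseteq u^{-n}\h_0$ for all $j$. If $N>2n$, then $wu^n\h_0\subseteq u^{n+1}\h_0$, so $w$ is regular.

Fix $i$, and let $Y_i$ be $\delta$-hyperbolic, with $\delta\ge1$. The Gromov products $(u^{-m}o\mid s_ju^{m'}o)_o$ are bounded for $m,m'\ge0$. So, for large $N$, the $\langle w\rangle$-translates of the finite set
\[F=\{g_ju^mo\mid 0\le j\le k,\ 0\le m\le N\}\]
form a quasi-geodesic whose constants do not depend on $N$. Let $R$ be a Morse constant for it, and put $\epsilon_0=200\delta+2R$. Since $u$ is WPD for $A$, we can choose $N$ such that only finitely many elements of $A$ move both $o$ and $u^{N-1}o$ by at most $2\epsilon_0$. We do so for all $i$ at once.

We claim that only finitely many $\psi\in\Aut_0(A)$ move every point of $F$ by at most $\epsilon_0$. Let $g\in\{u,g_1,\dots,g_k\}$. The points $o$ and $u^{N-1}o$ lie in $F$, and so do their $g$-translates. Hence the element $g^{-1}\psi g\psi^{-1}=g^{-1}\psi(g)$ of $A$ moves both points by at most $2\epsilon_0$. This leaves finitely many possibilities for $\psi(g)$. As these $g$ generate $A$, the claim follows.

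Now let $\epsilon$ be arbitrary, and let $\gamma$ be a geodesic from $w^{-M}o$ to $w^Mo$. For large $M$, the set $F$ lies within $R$ of the segment $\gamma_0$ obtained by removing length $2\epsilon+100\delta$ from each end of $\gamma$. An isometry moving the endpoints of $\gamma$ by at most $\epsilon$ agrees on $\gamma_0$, up to an error of $100\delta$, with a shift along $\gamma$ by an integer $c\in[-\epsilon,\epsilon]$. If $\phi_1$ and $\phi_2$ have the same shift, then $\phi_1^{-1}\phi_2$ moves every point of $F$ by at most $\epsilon_0$. By the claim, each value of $c$ arises from finitely many automorphisms. Thus $w$ is WPD.
\end{proof}

If $r>1$, we still have to pass from $\Aut_0(A)$ to $\Aut(A)$. We use the following form of \cite[Theorems~A and~B]{BBF}. Let a group act isometrically on a family of uniform quasi-lines, equipped with equivariant projections $\pi_\Lambda(\Lambda')\subseteq\Lambda$ for $\Lambda\ne\Lambda'$. Let $d_\Lambda(\Lambda',\Lambda'')$ be the diameter of $\pi_\Lambda(\Lambda')\cup\pi_\Lambda(\Lambda'')$. Suppose that, for some $\theta$:
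\begin{itemize}
\item all projections have diameter at most $\theta$;
\item for three distinct lines, at most one of the three numbers $d_\Lambda(\Lambda',\Lambda'')$ exceeds $\theta$;
\item for fixed $\Lambda'$ and $\Lambda''$, only finitely many $\Lambda$ satisfy $d_\Lambda(\Lambda',\Lambda'')>\theta$.
\end{itemize}
Then the group acts on a quasi-tree in which the lines embed isometrically and equivariantly, with uniformly bounded nearest point projections to each other. These axioms hold for nearest point projections between uniform quasi-geodesics of a hyperbolic space, as soon as the projections are uniformly bounded.

\begin{proof}[Proof of Theorem~\ref{thmC}]
Suppose that $\Gamma$ is irreducible. If it is disconnected, $A$ has infinitely many ends and the result is in \cite{GH}. So we are in the setting of Notation~\ref{not:AH}, and we take $w$ as in Proposition~\ref{prop:WPD}. The group $\Aut(A)$ contains $A$, so it is not virtually cyclic. If $r=1$ we are done.

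Let $r\ge2$. By irreducibility, $o$ is not Abelian. For $\psi\in\Aut(A)$ we have $\ess(\psi(o))=\emptyset$, so the parabolic closure of the derived subgroup of $\psi(o)$ is $gA_Vg^{-1}$ for some non-empty clique $V$. Hence $\psi(o)$ is uniformly close to $g\cdot o$ in all the $Y_i$ simultaneously.

Let $E$ be the commensurator of $\langle w\rangle$ in $\Aut(A)$. It is virtually cyclic, because $E\cap\Aut_0(A)$ is. We regard each coset $\Lambda=\phi E$ as a copy of a Cayley graph of $E$. For $\psi\in\Aut(A)$, let $\pi^i_\Lambda(\psi)$ be the set of $\chi\in\Lambda$ minimising $d_{Y_i}(\psi(o),\chi(o))$. Define
\[\pi_\Lambda(\psi)=\bigcup_{i=1}^r\pi^i_\Lambda(\psi),\qquad\pi_\Lambda(\Lambda')=\bigcup_{\psi\in\Lambda'}\pi_\Lambda(\psi).\]
These projections are $\Aut(A)$-equivariant by Lemma~\ref{lem:invariant}. By the previous paragraph and Lemma~\ref{lem:regular}, the sets $\pi_E(\psi)$ have uniformly bounded diameter. By equivariance, so do all the $\pi_\Lambda(\psi)$. Therefore $\pi_\Lambda$ agrees with $\pi^1_\Lambda$ up to a uniform error.

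The sets $\{\chi(o)\mid\chi\in\phi E\}$ are uniform quasi-geodesics in $Y_1$, and are quasi-axes of the elements $\phi(w)$. These elements form finitely many $\Aut_0(A)$-conjugacy classes of WPD elements, and those coming from different cosets have no common power. So the quasi-axes have uniformly bounded projections to each other. The three axioms therefore hold for the $\pi^1_\Lambda$, and hence for the $\pi_\Lambda$.

The element $w$ is loxodromic on the resulting quasi-tree. Given $\epsilon$, and $M$ large enough, an automorphism $\phi$ moving the points $1$ and $w^M$ of $E$ by at most $\epsilon$ must satisfy $\phi E=E$, since projections between distinct lines are bounded. It then lies in a finite ball of $E$. So $w$ is WPD, and $\Aut(A)$ is acylindrically hyperbolic.

Conversely, suppose that $\Gamma$ is reducible. If two irreducible factors of $A$ are non-Abelian, then $\Inn(A)$ is a product of two infinite groups. Otherwise $A=A_1\times\Z^k$, where $k\ge1$ and $A_1$ is centreless, and $\operatorname{Hom}(A_1,\Z^k)$ is an infinite Abelian normal subgroup of $\Aut(A)$. An acylindrically hyperbolic group has no normal subgroup of either kind \cite[Corollaries~1.5 and~7.2]{Osin}.
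\end{proof}

\section{Property $R_\infty$ for all non-Abelian Artin groups}\label{sec:R}

We deduce Theorem~\ref{thmD} from a general statement, which may be known to experts. The use of finite quotients in this setting goes back at least to Jabara \cite{Jab}, who considered automorphisms of finite order.

\begin{prop}\label{prop:linear}
Let $G$ be a finitely generated group with a homomorphism to $\operatorname{GL}_n(\C)$ whose image is not virtually solvable. Then $G$ has property $R_\infty$.
\end{prop}

\begin{proof}
By strong approximation \cite{Wei}, \cite[Window~9]{LS}, there are a finite index subgroup $G_0\le G$ and a Lie type such that, for infinitely many primes $p$, the group $G_0$ surjects onto the simple Chevalley group $L_p$ of this type over $\mathbb F_p$. After discarding finitely many primes, we may assume that $G_0$ is characteristic. The order of $\Out(L_p)$ is at most some constant $e$, independent of $p$.

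Suppose that $R(\phi)$ is finite. Then $R(\phi|_{G_0})\le c$, where $c=[G:G_0]R(\phi)$. The kernel of $G_0\to L_p$ has a finite $\phi$-orbit, say of length $k$. The quotient of $G_0$ by the intersection of this orbit is $L_p^k$, and $\phi$ permutes its factors cyclically. Its twisted conjugacy classes correspond bijectively to those of the automorphism $\alpha$ which $\phi^k$ induces on one factor. Hence $R(\alpha)\le c$.

In other words, $L_p$ has at most $c$ orbits when acting by conjugation on the coset $L_p\alpha\subseteq\Aut(L_p)$. An element $\beta$ of a largest orbit therefore centralises at most $c$ elements of $L_p$. These elements include $\langle\beta\rangle\cap L_p$, so $\beta$ has order at most $ec$. By Hartley's theorem \cite{Har}, the order of a non-Abelian finite simple group is bounded in terms of the order of an automorphism and its number of fixed points. This is a contradiction for large $p$.
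\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmD}]
The automorphism $-1$ of $\Z^n$ has $2^n$ twisted conjugacy classes. Now suppose that $A_\Gamma$ is not Abelian, so that $m_{ab}\ne2$ for two distinct vertices $a,b$. The generalised Burau representation \cite{Squ} has a specialisation on $\C^S$ given by
\[s(e_s)=e_s,\qquad s(e_t)=e_t+2\sqrt{-1}\cos(\pi/m_{st})\,e_s\quad(t\ne s).\]
On the invariant plane spanned by $e_a$ and $e_b$, the elements $a$ and $b$ act as non-trivial unipotent matrices with different fixed lines. They generate a Zariski dense subgroup of $\operatorname{SL}_2(\C)$, so Proposition~\ref{prop:linear} applies.
\end{proof}

\end{document}
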